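\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\hf}{\tfrac12}
\newcommand{\I}{\mathrm{I}}
\newcommand{\MW}{\mathrm{MW}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\pf}{\noindent\textbf{Proof:}\quad}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Miyamoto involutions, rational elliptic surfaces\\ and McKay's observations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
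\maketitle

\begin{abstract}
\noindent
We derive McKay's $E_8$, $E_7$ and $E_6$ observations on the Monster, the Baby Monster and the largest Fischer group from one construction.
Take four Miyamoto involutions with product one in a holomorphic VOA of moonshine type.
Apart from one explicit case, their four-point function is non-zero and determines an extremal rational elliptic surface.
The Mordell--Weil group of the surface is dual to the group generated by the pairwise products of the involutions, and the four-point function is, up to a power of $\eta$, a theta function of the $E_8$ lattice of the surface.
Marking a fibre of type $\I_1$, $\I_2$ or $\I_3$ gives McKay's three diagrams.
All twelve extremal rational elliptic surfaces with non-constant $j$-invariant arise from the moonshine VOA.
\end{abstract}

\section{Introduction}

The product of two 2A-involutions of the Monster $\M$ lies in one of nine conjugacy classes.
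McKay observed that these classes can be placed on the affine $E_8$ diagram so that the order of each class is the label of its node (see \cite{C}):
\begin{equation}\label{mckay}
\begin{array}{c@{\,}c@{\,}c@{\,}c@{\,}c@{\,}c@{\,}c@{\,}c@{\,}c@{\,}c@{\,}c@{\,}c@{\,}c@{\,}c@{\,}c}
&&&&&&&&&&3C&&&&\\
&&&&&&&&&&|&&&&\\
1A&-&2A&-&3A&-&4A&-&5A&-&6A&-&4B&-&2B.
\end{array}
\end{equation}
He made parallel observations for the $\{3,4\}$-transpositions of the Baby Monster $\B$ and the affine $E_7$ diagram, and for the 3-transpositions of $Fi_{24}$ and the affine $E_6$ diagram.
In these two cases symmetric nodes carry the same class.
Explaining the three observations is an old problem of moonshine; see \cite{G} \cite{HM}.

The 2A-involutions are the Miyamoto involutions of the Ising vectors of the moonshine vertex operator algebra (VOA) $V^\natural$ \cite{M1}, so the problem can be posed for VOAs.
Miyamoto \cite{M3} and Sakuma and Yamauchi \cite{SY} treated the node $3A$.
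Lam, Yamada and Yamauchi \cite{LYY} built from each node of \eqref{mckay} a VOA generated by two Ising vectors.
H\"ohn, Lam and Yamauchi \cite{HLY} carried out a similar programme for $E_7$ and $E_6$, and Griess and Lam \cite{GL} followed the node $3C$ through the Leech lattice into $\M$.
These constructions take the root lattice as their input.
In the other direction, Sakuma \cite{S} proved that two Ising vectors in any VOA of moonshine type have one of the Monster's inner products and that the product of their involutions has order at most six.
His proof is a computation in the Griess algebra, in which no root system appears.
Duncan \cite{D} recovered \eqref{mckay} from the arithmetic groups attached to the nine classes.
He and McKay \cite{HM} found numerical links between the three sporadic groups and the del Pezzo surfaces of degree $1$, $2$ and $3$.

In this paper we start from the involutions and produce the root lattices.
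Throughout, $V$ is a \emph{holomorphic VOA of moonshine type}: it is strongly rational and holomorphic, $V_1=0$, and it is the complexification of a real VOA with a positive definite invariant form.
The central charge is arbitrary.
We write $\rho(g)$ for the lowest weight of the irreducible $g$-twisted $V$-module.
For a Miyamoto involution the lowest weight space is a line of weight $\hf$.
Hence four Miyamoto involutions with product one have a four-point function, which we regard as a function $F(\tau)$ on the upper half plane $\HH$.

\begin{thm}\label{main}
Let $t_1,t_2,t_3,t_4$ be Miyamoto involutions of $V$ with $t_1t_2t_3t_4=1$, and put $A=\la t_1t_2,t_2t_3\ra$.
Then $A$ is a finite abelian group, and $F=0$ if and only if $A\simeq\Z_2^2$ and $\rho(g)=1$ for its three involutions $g$.
In all other cases the following hold.
\begin{enumerate}
\item[(1)] $F$ determines a rational elliptic surface $S$ with finite Mordell--Weil group and non-constant $j$-invariant. The possibilities are listed in Table~\ref{tab}.
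\item[(2)] Let $\Lambda\simeq E_8$ be the frame lattice of $S$, and let $T\subset\Lambda$ be the root lattice of the reducible fibres.
Then $A$ is isomorphic to $T^*/\Lambda$, the dual of $\MW(S)=\Lambda/T$, canonically up to sign.
\item[(3)] For representatives $\lambda,\mu\in T^*$ of $t_2t_3$ and $(t_1t_2)^{\pm1}$, with the sign fixed in Section 4.1, and for a constant $c\ne0$,
\[
\eta(\tau)^{12}F(\tau)=c\sum_{v\in\lambda+\Lambda}e^{-2\pi i(v,\mu)}q^{(v,v)/2},\qquad q=e^{2\pi i\tau}.
\]
\end{enumerate}
\end{thm}

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{r|l|l|l|l|l}
 & $A$ & $\rho$ at the cusps & signature & singular fibres & $T$\\ \hline
1 & $1$ & $0$ & $(2,2,\infty)$ & $\I_1,\I_1,\mathrm{II}^*$ & $E_8$\\
2 & $\Z_2$ & $0,\frac12$ & $(2,2,\infty)$ & $\I_1,\I_2,\mathrm{III}^*$ & $A_1E_7$\\
3 & $\Z_3$ & $0,\frac23$ & $(2,2,\infty)$ & $\I_1,\I_3,\mathrm{IV}^*$ & $A_2E_6$\\
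4 & $\Z_4$ & $0,\frac34,1$ & $(2,2,\infty)$ & $\I_1,\I_4,\I_1^*$ & $A_3D_5$\\
5 & $\Z_5$ & $0,0,\frac45,\frac45$ & $(2,2,2,2)$ & $\I_1,\I_1,\I_5,\I_5$ & $A_4^2$\\
6 & $\Z_6$ & $0,\frac12,\frac23,\frac56$ & $(2,2,2,2)$ & $\I_1,\I_2,\I_3,\I_6$ & $A_1A_2A_5$\\
7 & $\Z_4$ & $0,\frac78,\frac12$ & $(2,4,4)$ & $\I_1,\I_1,\I_2,\I_8$ & $A_1A_7$\\
8 & $\Z_2$ & $0,1$ & $(2,2,\infty)$ & $\I_1,\I_1,\I_4^*$ & $D_8$\\
9 & $\Z_3$ & $0,\frac89$ & $(2,3,6)$ & $\I_1,\I_1,\I_1,\I_9$ & $A_8$\\
10 & $\Z_2^2$ & $\frac12,\frac12,1$ & $(2,2,\infty)$ & $\I_2,\I_2,\I_2^*$ & $A_1^2D_6$\\
11 & $\Z_2\times\Z_4$ & $\frac12,\frac12,\frac34,\frac34$ & $(2,2,2,2)$ & $\I_2,\I_2,\I_4,\I_4$ & $A_1^2A_3^2$\\
12 & $\Z_3^2$ & $\frac23,\frac23,\frac23,\frac23$ & $(2,2,2,2)$ & $\I_3,\I_3,\I_3,\I_3$ & $A_2^4$
\end{tabular}
\caption{The twelve cases. The third and fourth columns are defined in Section 4.}\label{tab}
\end{table}

The surfaces in Table~\ref{tab} are exactly the extremal rational elliptic surfaces with non-constant $j$-invariant, as classified by Miranda and Persson \cite{MP}.
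McKay's diagrams appear when one fibre is marked.
For an automorphism $g$, let $D_g$ be the set of Miyamoto involutions $s$ such that $sg$ is again a Miyamoto involution.

\begin{thm}\label{diagram}
Let $g$ have order $N$ and $\rho(g)=1-1/N$, and let $s,s'\in D_g$.
Then $N\le6$, and the surface attached to $(s,s',s'g,sg)$ has a fibre of type $\I_N$ corresponding to $g$.
The orthogonal complement in $\Lambda$ of the root lattice of this fibre is
\[
R=E_8,\ E_7,\ E_6,\ D_5,\ A_4,\ A_2A_1\qquad\text{for }N=1,2,3,4,5,6.
\]
For $N\le5$, the Dynkin diagram of the remaining fibres is the affine diagram of $R$ with one node deleted.
This node is determined up to a symmetry of the diagram, and its label is the order of $ss'$ modulo $\la g\ra$.
For $N=6$ we have $ss'\in\la g\ra$.
\end{thm}

For $V=V^\natural$ and $g$ in the class $1A$, $2A$ or $3A$, this gives McKay's three correspondences, and all twelve surfaces occur (Theorem~\ref{monster}).

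The idea of the proof is that $F$ has weight $-2$, so that $d\tau/F$ defines a flat metric on a modular curve.
The condition $V_1=0$ forces the cone angle at every cusp to be at most $\pi$.
By the Gauss--Bonnet formula the curve is then a Euclidean orbifold, and the $j$-function on its universal cover gives the surface.
No computation in a Griess algebra is needed.

Several ingredients have a history.
The braid action on triples of 2A-involutions is the one behind Norton's nets \cite{N}.
Writing a correlator of four twist fields as a function of $\tau$ goes back to \cite{DFMS}, and counting the zeros of correlators goes back to \cite{MMS}.
Section 3 uses the parafermion construction of \cite{ZF} \cite{DL}; see \cite{BHLLR} for parafermions in $V^\natural$.
The numerical bounds $6$, $4$ and $3$ in Theorem~\ref{diagram} are not new (cf.\ \cite{S} \cite{HLY}), and Sakuma's bound does not need $V$ to be holomorphic.
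The new results are the surface, the root lattices obtained from it, and the theta function formula.
That every node actually occurs in $V^\natural$ is taken from the known structure of $\M$.

\section{Preliminaries}

\subsection{Miyamoto involutions and twisted modules}

An \emph{Ising vector} is a Virasoro vector $e$ in the real form of $V$ that generates $L(\hf,0)$.
It gives a decomposition
\[
V=L(\hf,0)\otimes W_0\ \oplus\ L(\hf,\hf)\otimes W_{1/2}\ \oplus\ L(\hf,\tfrac1{16})\otimes W_{1/16}.
\]
The \emph{Miyamoto involution} $\tau_e$ is the automorphism that is $1$ on the first two summands and $-1$ on the third \cite{M1}.

There are only finitely many Ising vectors \cite[Section 9]{M2}.
Thus some power of $\tau_e\tau_f$ fixes all of them.
This power commutes with $\tau_e$ and is also inverted by $\tau_e$, so $\tau_e\tau_f$ has finite order.

Let $G$ be a finite solvable group generated by Miyamoto involutions.
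The fixed point subalgebra of any subgroup of $G$ is strongly rational \cite{CM}.
For $g\in G$ there is a unique irreducible $g$-twisted module $V(g)$, and its lowest weight $\rho(g)$ is rational \cite{DLM}.
We have
\begin{equation}\label{pos}
\rho(g)>0\qquad\text{for }g\ne1.
\end{equation}
Indeed, every irreducible module of a simple unitary strongly rational VOA is unitarizable \cite{O}, and we apply this to $V^G$.
Weights are then non-negative.
A vector of weight zero is killed by $L(-1)$, so it generates a copy of $V^G$, and this happens only in $V$.
This is our only use of \cite{O}.
For $V^\natural$, \eqref{pos} can also be read from the McKay--Thompson series \cite{CN} \cite{B} \cite{DLM}.

We need the following facts from \cite[Sections 4 and 5]{EMS}.
Let $g$ have order $n$.
The weights of $V(g)$ lie in $\rho(g)+\frac1n\Z$, and sorting them modulo $\Z$ splits $V(g)$ into $n$ irreducible $V^{\la g\ra}$-modules.
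All irreducible $V^{\la g\ra}$-modules are simple currents, and the weight modulo $\Z$ is a quadratic form on the fusion group.
The same is true after tensoring with a lattice VOA.
Given \eqref{pos}, the sum of the modules in an isotropic subgroup is a strongly rational VOA.

\begin{lem}\label{fermion}
For a Miyamoto involution $s$ we have $\rho(s)=\hf$ and $\dim V(s)_{1/2}=1$.
\end{lem}

\pf
The argument is that of \cite{Y}.
Let $s=\tau_e$.
The subalgebra $L(\hf,0)\otimes W_0$ is obtained from $V$ by taking fixed points twice under a group of order at most two, so it is strongly rational.
Its simple current $J=L(\hf,\hf)\otimes W_0$ has monodromy $1,1,-1$ with the three summands of $V$.
Hence the module induced from $J$ is irreducible and $s$-twisted, and the Ising fusion rules give
\[
V(s)=L(\hf,\hf)\otimes W_0\ \oplus\ L(\hf,0)\otimes W_{1/2}\ \oplus\ L(\hf,\tfrac1{16})\otimes W_{1/16}.
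\]
Since $V_1=0$, the last two summands have weights at least $3/2$.
\qed

\medskip
We fix a vector $\psi_s$ spanning $V(s)_{1/2}$, and write $\psi_s'$ for the dual functional.

\subsection{Intertwining operators}

The $V^G$-modules form a modular tensor category \cite{H2}, in which $V$ is a commutative algebra.
The modules over this algebra are the direct sums of the $V(g)$, and they form a braided $G$-crossed category \cite[Main Theorem 1]{McR}.
This category is rigid, and its duals are also duals as $V^G$-modules \cite[Theorem 1.15]{KO}.
Each degree contains one simple object, so every $V(g)$ is invertible and $V(g)\boxtimes_VV(h)\simeq V(gh)$.
Let $\Y_{g,h}$ be the $V^G$-intertwining operator of type $V(g)\times V(h)\to V(gh)$ given by this isomorphism.
It is unique up to a non-zero scalar.

Consider the correlation functions
\[
\la w',\Y_{g_1,g_2g_3}(w_1,z_1)\Y_{g_2,g_3}(w_2,z_2)e^{z_3L(-1)}w_3\ra,\qquad w_i\in V(g_i).
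\]
They extend to multivalued holomorphic functions of distinct $z_1,z_2,z_3$.
Continuation along an elementary braid corresponds to composition with the braiding of $V^G$-modules \cite{H1}.
This braiding descends to the crossed braiding
\[
V(g)\boxtimes_VV(h)\simeq V(ghg^{-1})\boxtimes_VV(g),
\]
where $V(h)$ is identified with $V(ghg^{-1})$ by a weight-preserving map \cite{McR}.
An isomorphism from the triple product to $V(g_1g_2g_3)$ is unique up to a scalar.
Therefore continuation along the elementary braids gives non-zero multiples of the corresponding functions for the triples
\begin{equation}\label{hurwitz}
(g_1g_2g_1^{-1},\,g_1,\,g_3)\qquad\text{and}\qquad(g_1,\,g_2g_3g_2^{-1},\,g_2).
\end{equation}

\subsection{Rational elliptic surfaces}

The facts in this subsection can be found in \cite{SS}.
Let $P,Q\in\C[\xi]$ have degrees at most $4$ and $6$, and suppose that $j=1728P^3/(P^3-Q^2)$ is not constant.
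Then
\begin{equation}\label{weier}
y^2=x^3-3P(\xi)x+2Q(\xi)
\end{equation}
is a minimal Weierstrass model of a rational elliptic surface $S\to\PP^1$.
The Euler numbers of its singular fibres add up to $12$.

The \emph{frame lattice} $\Lambda$ is the orthogonal complement of the zero section and a fibre in $H^2(S,\Z)$, with the sign of the form reversed.
It is isomorphic to $E_8$.
The fibre components that miss the zero section span a root lattice $T\subset\Lambda$, and the group of sections is $\MW(S)\simeq\Lambda/T$.
A singular fibre of Euler number $\epsilon$ contributes $\epsilon-1$ to the rank of $T$ if it is multiplicative, and $\epsilon-2$ if it is additive.
The surface is \emph{extremal} if $T$ has rank $8$.

The torsion sections are the monodromy invariant elements of $H^1(S_\xi,\Q/\Z)$, where $S_\xi$ is a smooth fibre.
Consider a fibre $\I_k$ with vanishing cycle $\delta$, and number its components cyclically, starting from the zero component.
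A torsion section $\chi$ meets component $i$ exactly when $\chi(\delta)=\pm i/k$, with a sign independent of $\chi$; this is visible on the Tate curve.
The fibre contributes a summand $A_{k-1}$ to $T$.
Let $\varpi\in A_{k-1}^*$ be the first fundamental weight, with $\varpi=0$ if $k=1$.
Pairing the class of $\chi$ in $\Lambda/T$ with $\varpi$ also gives $\pm i/k$, so
\begin{equation}\label{local}
\chi(\delta)=\pm(\chi,\varpi)\ \text{ in }\Q/\Z,\qquad(\varpi,\varpi)=1-1/k.
\end{equation}

\section{Twisted modules of weight less than one}

In this section $g\in G$ has order $n$, and $U=V^{\la g\ra}$.

\begin{lem}\label{para}
Suppose that $\rho(g)<1$.
Then $\rho(g)=1-1/k$ for a positive integer $k$ divisible by $n$.
The vectors of $V(g)$ of weight less than one form a one-dimensional space.
\end{lem}

\pf
For $g=1$ this is clear, so let $g\ne1$.
Let $h<1$ be a weight of $V(g)$, and let $K$ be the irreducible $U$-submodule containing $V(g)_h$.
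Choose a multiple $m$ of the order of $K$ in the fusion group such that $mh\in\Z$.
Take a vector $\alpha$ with $(\alpha,\alpha)=2(1-h)$, and put $L=\Z m\alpha$.
Then $L$ is even, $\alpha\in L^*$, and $K\otimes V_{\alpha+L}$ has integral weights.
Hence
\[
W=\bigoplus_{i\bmod m}K^{\boxtimes i}\otimes V_{i\alpha+L}
\]
is a strongly rational VOA, and the Lie algebra $W_1$ is reductive \cite{DM1}.

Since $U_1=0$, the centralizer of $\alpha(-1)$ in $W_1$ is $\C\alpha(-1)$.
Thus $W_1$ has rank one.
It contains the non-zero space $V(g)_h\otimes e^\alpha$ of charge $\alpha$.
Therefore $W_1\simeq\mathfrak{sl}_2$ with roots $\pm\alpha$, and $\dim V(g)_h=1$.
The level is $k=2/(\alpha,\alpha)=1/(1-h)$, and it is a positive integer by \cite{DM2}.

Let $E\in W_1$ be a root vector for $\alpha$.
The vector $E(-1)^k\mathbf 1$ is non-zero and has weight $k$ and charge $k\alpha$.
The vector $e^{k\alpha}$ already has weight $k^2(1-h)=k$.
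So $K^{\boxtimes k}\subset V(g^k)$ has a vector of weight zero.
By \eqref{pos}, $g^k=1$ and $K^{\boxtimes k}=U$.

Thus every weight $h<1$ of $V(g)$ lies in $[1-1/n,1)$.
Two weights of $V(g)$ differ by a multiple of $1/n$, so there is only one such weight.
\qed

\begin{lem}\label{gap}
If $n=2$ and $\rho(g)=\hf$, then $V(g)_1=0$.
\end{lem}

\pf
Write $V=U\oplus V^-$ and $V(g)=K\oplus K'$, where $K'$ has integral weights.
Then $K\boxtimes V^-=K'$.
In the preceding proof $k=2$ and $K^{\boxtimes2}=U$, so we may take $m=2$, $(\alpha,\alpha)=1$ and $L=2\Z\alpha$.
The induced module
\[
V^-\otimes V_{\alpha/2+L}\ \oplus\ K'\otimes V_{-\alpha/2+L}
\]
has all its weights in $\frac18+\Z$, so it is an untwisted $W$-module.
Its subspace of weight $9/8$ is a finite-dimensional $\mathfrak{sl}_2$-module, in which the charges $\pm\alpha/2$ have equal multiplicity.
The charge $\alpha/2$ does not occur there, because $V^-_0=V^-_1=0$.
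Hence $V(g)_1\otimes e^{-\alpha/2}=0$.
\qed

\section{Four Miyamoto involutions with product one}

Let $t=(t_1,t_2,t_3,t_4)$ be as in Theorem~\ref{main}, and put $x=t_1t_2$ and $y=t_2t_3$.
The involution $t_2$ inverts $x$ and $y$, and $t_4=t_2x^{-1}y$.
So $t_4^2=1$ says that $x$ and $y$ commute.
Both have finite order.
Hence $A=\la x,y\ra$ is finite abelian, every $t_i$ inverts $A$, and the $t_i$ generate a finite solvable group.
We take this group as $G$.
The arguments below are equally valid for any larger $G$ as in Section 2.1.

\subsection{The four-point function}

Define
\begin{equation}\label{f}
\begin{aligned}
f_t(z_1,z_2,z_3)&=\la\psi_{t_4}',\Y_{t_1,y}(\psi_{t_1},z_1-z_3)\Y_{t_2,t_3}(\psi_{t_2},z_2-z_3)\psi_{t_3}\ra\\
&=\sum_h c_h(t)\,(z_1-z_3)^{-h}(z_2-z_3)^{h-1},
\end{aligned}
\end{equation}
where $h$ runs over the weights of $V(y)$.
Since $\psi_{t_4}'$ kills the image of $L(-1)$, this is one of the functions of Section 2.2.
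It is homogeneous of degree $-1$.

\begin{lem}\label{vac}
If $t_2=t_3$, then $c_0(t)\ne0$.
\end{lem}

\pf
Here $y=1$ and $t_1=t_4$.
The vacuum coefficient of $\Y_{t_2,t_2}$ gives the duality pairing of $V(t_2)$ with itself.
This pairing is non-degenerate, so it is non-zero on the line $\C\psi_{t_2}$.
Also, $\Y_{t_1,1}(\psi_{t_1},z)\mathbf 1$ is a non-zero multiple of $e^{zL(-1)}\psi_{t_1}$.
The number $c_0(t)$ is the product of these two coefficients.
\qed

\medskip
Let $e_1,e_2,e_3$ be the values of the Weierstrass function of $\Z+\Z\tau$ at $\frac12$, $\frac{1+\tau}2$, $\frac\tau2$.
Set
\[
F(\tau)=F_t(\tau)=f_t(e_1(\tau),e_2(\tau),e_3(\tau)).
\]
This is a holomorphic function on $\HH$, defined up to a non-zero constant.

The moves \eqref{hurwitz} fix $t_4$.
They act on the pair $(x,y)$, which then determines $t$, by
\[
(x,y)\mapsto(x,xy),\qquad(x,y)\mapsto(xy^{-1},y).
\]
This is the usual action of the braid group through $SL_2(\Z)$ on the homology of the double cover branched at $z_1,z_2,z_3,\infty$.
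We therefore encode $t$ by the surjection
\[
\phi:\Z+\Z\tau\to A,\qquad\phi(1)=y,\quad\phi(\tau)=x^{\pm1},
\]
with the sign chosen so that the two actions agree.
The full twist replaces $\phi$ by $-\phi$ and does not change $f_t$.

Let $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\Z)$.
The $e_i(\gamma\tau)$ are a permutation of the numbers $(c\tau+d)^2e_i(\tau)$.
A path from $\tau$ to $\gamma\tau$, followed by rescaling, is a braid lying over $\pm\gamma$.
Section 2.2 and Lemma~\ref{fermion} now give
\begin{equation}\label{mod}
(c\tau+d)^2F_t(\gamma\tau)=c_\gamma F_{t'}(\tau),\qquad c_\gamma\ne0,
\end{equation}
where $t'$ is obtained from $t$ by that braid.
In particular, $F$ has weight $-2$, with a multiplier, for the stabilizer $\Gamma\subset PSL_2(\Z)$ of $\pm\phi$.
Let $Y$ be the compactification of $\Gamma\backslash\HH$.

A cusp $p$ of $Y$ is represented by a primitive vector $\delta\in\Z+\Z\tau$.
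Put $g_p=\phi(\delta)$, which is defined up to inversion, and let $n_p$ be its order.
The $n_p$-th power of the transvection along $\delta$ fixes $\phi$, so the width $w_p$ of $p$ divides $n_p$.
Moving $p$ to $i\infty$ by \eqref{mod} replaces $t$ by a quadruple $t'$ with $t_2't_3'=g_p^{\pm1}$.

Suppose that $F\ne0$.
As $\tau\to i\infty$, the difference $e_1-e_3$ tends to $\pi^2$ and $e_2-e_3\sim16\pi^2q^{1/2}$.
By \eqref{f} and \eqref{mod},
\begin{equation}\label{cusp}
F_{t'}(\tau)=q^{(r_p-1)/2}\bigl(c+O(q^{1/w_p})\bigr),\qquad c\ne0,
\end{equation}
where $r_p$ is a weight of $V(g_p)$ and the bracket is a convergent power series in $q^{1/w_p}$.
If $r_p<1$, then Lemma~\ref{para} gives
\begin{equation}\label{k}
r_p=\rho(g_p)=1-1/k_p,\qquad w_p\mid n_p\mid k_p.
\end{equation}
If $n_p=1$, then $k_p=1$ by Lemma~\ref{vac}.

\subsection{The flat metric}

Assume that $F\ne0$.
The differential $d\tau/F$ is multivalued on $Y$, and its branches differ by constant factors.
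In a local coordinate $\zeta$ at $p\in Y$ it is a unit times $\zeta^{a_p-1}d\zeta$.
Here
\[
a_p=\frac{w_p(1-r_p)}2\ \text{ at a cusp},\qquad a_p=\frac{1-\nu_p}{\ell_p}\ \text{ at a point of }\Gamma\backslash\HH,
\]
where $\ell_p$ is the order of the stabilizer in $\Gamma$ and $\nu_p$ is the order of vanishing of $F$ on $\HH$.
Divide $d\tau/F$ by a meromorphic differential on $Y$, and apply the residue theorem to the logarithmic derivative of the quotient.
This gives
\begin{equation}\label{GB}
\sum_{p\in Y}(1-a_p)=2-2\,\mathrm{genus}(Y).
\end{equation}
We call the cusps and the elliptic points of $Y$ \emph{special}.

\begin{prop}\label{euclid}
The curve $Y$ has genus zero, and $a_p=1$ at every non-special point.
At the special points $a_p=1/m_p$ with $m_p\in\{2,3,\dots,\infty\}$, and the signature $(m_p)$ is one of
\[
(2,2,2,2),\qquad(2,4,4),\qquad(2,3,6),\qquad(2,2,\infty).
\]
\end{prop}

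\pf
At a cusp with $r_p<1$, \eqref{k} shows that $a_p=1/m_p$ for the even integer $m_p=2k_p/w_p$.
At a cusp with $r_p\ge1$, and at a zero of $F$, we have $a_p\le0$.
At all other points $a_p=1/\ell_p$.
So all terms in \eqref{GB} are non-negative, and each special point contributes at least $\hf$.
Since $Y$ has a cusp, its genus is zero.
As $\Gamma\backslash\HH$ is hyperbolic, there are then at least three special points.

Suppose that $a_p\le0$ for some $p$.
Then $p$ contributes at least $1$, and the total is $2$.
This forces $p$ to be special, $a_p=0$, and the existence of exactly two other special points, each with $a=\hf$.
The signature is $(2,2,\infty)$.

Otherwise $\sum(1-1/m_p)=2$ with all $m_p$ finite.
The only solution missing from our list is $(3,3,3)$.
It is excluded because $m_p$ is even at a cusp.
\qed

\begin{prop}\label{list}
We have $r_p=\rho(g_p)$ at every cusp.
The group $A$, these weights and the signature are as in one of the rows of Table~\ref{tab}.
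\end{prop}

\pf
Write $A\simeq\Z_d\times\Z_n$ with $d\mid n$.
In a suitable basis, $\Gamma$ is the image of $\Gamma_1(n)\cap\Gamma(d)$.
For $n\ge3$ its index in $PSL_2(\Z)$ is $\hf dn^2\prod_{l\mid n}(1-l^{-2})$, where $l$ runs over primes.
Since $Y$ has genus zero and at most four special points, the area formula shows that the index is at most $12$.
This leaves nine groups, with the following special points.
\[
\begin{array}{l|l|l}
A&\text{cusps }(n_p,w_p)&\text{orders of elliptic points}\\ \hline
1&(1,1)&2,\ 3\\
\Z_2&(1,1),(2,2)&2\\
\Z_3&(1,1),(3,3)&3\\
\Z_4&(1,1),(4,4),(2,1)&\\
\Z_2^2&(2,2),(2,2),(2,2)&\\
\Z_5&(1,1),(1,1),(5,5),(5,5)&\\
\Z_6&(1,1),(2,2),(3,3),(6,6)&\\
\Z_2\times\Z_4&(2,2),(2,2),(4,4),(4,4)&\\
\Z_3^2&(3,3),(3,3),(3,3),(3,3)&
\end{array}
\]
A cusp $(1,1)$ has $m_p=2$.
Any other cusp has $m_p=2k_p/w_p$ with $n_p\mid k_p$, or it has $m_p=\infty$ and $r_p=1$.
An elliptic point has $m_p=\ell_p$ or $m_p=\infty$.
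We compare this with Proposition~\ref{euclid}.

For the last four groups the signature is $(2,2,2,2)$, so $k_p=w_p$.
These are rows 5, 6, 11 and 12.

For $A=1$, the point of order three must have $m_p=\infty$, which is row 1.
For $A=\Z_2$, the signature must be $(2,2,\infty)$.
The value $\infty$ is taken at the elliptic point (row 2) or at the cusp $(2,2)$ (row 8).

For $A=\Z_3$, either the elliptic point has $m_p=\infty$ and the cusp $(3,3)$ has $k_p=3$ (row 3), or the signature is $(2,3,6)$ and $k_p=9$ (row 9).

For $A=\Z_4$, the cusp $(2,1)$ has $m_p\in4\Z\cup\{\infty\}$.
Either it has $m_p=\infty$ and the cusp $(4,4)$ has $k_p=4$ (row 4), or the signature is $(2,4,4)$ and these two cusps have $k_p=2$ and $k_p=8$ (row 7).

Finally let $A=\Z_2^2$.
Each $g_p$ is a product $ab$ of two Miyamoto involutions.
The quadruple $(a,a,b,b)$ has a cusp with trivial group element, so its four-point function is non-zero by Lemma~\ref{vac}.
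The case $A=\Z_2$ then shows that $V(g_p)$ has a weight $\hf$ or $1$.
So all its weights lie in $\hf\Z$, and $m_p\in\{2,\infty\}$.
This is row 10.

It remains to prove $r_p=\rho(g_p)$ when $r_p=1$.
In all these cases $n_p=2$, so $\rho(g_p)$ is $\hf$ or $1$.
Lemma~\ref{gap} excludes $\hf$.
\qed

\subsection{Non-vanishing}

\begin{prop}\label{nonzero}
We have $F_t=0$ if and only if $A\simeq\Z_2^2$ and $\rho(g)=1$ for its three involutions.
\end{prop}

\pf
In the stated case $F_t=0$, because these data do not occur in Table~\ref{tab}.

For the converse, let $a,b\in G$ be any two Miyamoto involutions.
As we have seen, Proposition~\ref{list} applies to $(a,a,b,b)$.
It gives two facts.
First, either $\rho(ab)<1$, or $ab$ has order two and $\rho(ab)=1$.
Second, the coefficient $c_{\rho(ab)}$ of this quadruple is non-zero.

Suppose that $\rho(ab)<1$, and let $v_{ab}$ span the lowest weight space of $V(ab)$ (Lemma~\ref{para}).
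Put $\kappa(a,b)=\la\psi_b',\Y_{a,ab}(\psi_a,1)v_{ab}\ra$, and let $\kappa'(a,b)$ be the coefficient of $v_{ab}$ in $\Y_{a,b}(\psi_a,1)\psi_b$.
The coefficient $c_{\rho(ab)}$ equals $\kappa(a,b)\kappa'(a,b)$, so both factors are non-zero.

Now suppose that $\rho(g_p)<1$ at some cusp of $t$.
After a braid we may assume that $g_p=t_2t_3=t_1t_4$.
Then
\[
c_{\rho(g_p)}(t)=\kappa(t_1,t_4)\,\kappa'(t_2,t_3)\ne0.
\]
If there is no such cusp, then by the first fact $x$, $y$ and $xy$ all have order two and $\rho=1$.
This is the stated case.
\qed

\subsection{Construction of the surface}

From now on $F\ne0$.
The multipliers of $d\tau/F$ around the special points are $e^{2\pi ia_p}$, and these loops generate the fundamental group of the punctured sphere.
So $|d\tau/F|$ is a well-defined flat metric.
It has cone angle $2\pi/m_p$ at $p$, or a cylindrical end if $m_p=\infty$.
Thus $Y$, with the point $m_p=\infty$ removed, is a complete Euclidean orbifold $\C/\Omega$, where $\Omega$ is a discrete group of orientation-preserving motions.
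If $u$ is the coordinate on $\C$, then locally $du$ is a constant multiple of $d\tau/F$.

Call a point of $\C$ a \emph{pole} if it lies over a cusp.
Away from the poles, $\tau$ is a locally invertible holomorphic function of $u$, well defined up to $\Gamma$.
At a pole $u_0$ over $p$, \eqref{cusp} gives
\begin{equation}\label{pole}
q=(u-u_0)^{2k_p}\cdot(\text{unit}).
\end{equation}

Since $m_p$ is even at a cusp, the half-turn about any pole lies in $\Omega$.
Let $\Omega_0\subset\Omega$ be the subgroup generated by these half-turns.
After an affine change of $u$, one of the following holds.
\begin{itemize}
\item[(a)] \emph{The signature is not $(2,2,\infty)$.}
Then $|A|>2$ by Table~\ref{tab}, so $Y$ has no elliptic point of order two.
Every half-turn in $\Omega$ is therefore centred at a pole.
Hence $\Omega_0=\{u\mapsto\pm u+b\mid b\in\mathcal L\}$ for a lattice $\mathcal L$, and the set of poles is $\hf\mathcal L$.
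Put $\xi=\wp_{\mathcal L}(u)$.
\item[(b)] \emph{The signature is $(2,2,\infty)$.}
By Table~\ref{tab}, at least one of the two points with $m_p=2$ is a cusp.
So the poles form an arithmetic progression, which we take to be $\pi\Z$.
Put $\xi=\cos u$.
\end{itemize}
In both cases $\xi$ is a coordinate on $\C/\Omega_0$, and the ramification points of $u\mapsto\xi$ are exactly the poles.
With primes denoting $d/du$, define
\[
P=E_4(\tau)\,(\tau'\xi')^2,\qquad Q=E_6(\tau)\,(\tau'\xi')^3,
\]
where $E_4$ and $E_6$ are the normalized Eisenstein series.
These functions are single-valued, because $\tau'$ transforms with weight $-2$.
They are invariant under $\Omega_0$, because $\tau'$ and $\xi'$ change sign together.

\begin{thm}\label{surface}
$P$ and $Q$ are polynomials in $\xi$, and \eqref{weier} defines an extremal rational elliptic surface $S$.
It has a fibre $\I_{k_p}$ at each branch point of $\xi$ lying over a cusp $p$.
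In case (b) it also has an additive fibre at $\xi=\infty$.
There are no other singular fibres, and the configuration is the one in Table~\ref{tab}.
\end{thm}

\pf
We have $P^3-Q^2=1728\,\eta(\tau)^{24}(\tau'\xi')^6$, which is non-zero away from the poles.

At a pole $u_0$ where $\xi$ is finite, \eqref{pole} shows that $\tau'$ has a simple pole, while $\xi'$ has a simple zero.
So $P$ and $Q$ are holomorphic and non-zero there, and $P^3-Q^2$ vanishes to order $k_p$ in $\xi$.
This is a fibre $\I_{k_p}$.

In case (a), near $u=0$ we have $\tau'\xi'\sim cu^{-4}\sim c\xi^2$ with $c\ne0$.
So $P$, $Q$ and $P^3-Q^2$ have degrees $4$, $6$ and $12-k_p$, and the fibre at $\xi=\infty$ is again $\I_{k_p}$.

In case (b), fix a branch of $\tau$ for large $\mathrm{Im}\,u$.
As $\mathrm{Im}\,u\to\infty$, it tends either to a zero of $F$ or to a cusp with $r_p=1$, which we move to $i\infty$.
In both cases $\tau'=cF(\tau)$, $E_4(\tau)$ and $E_6(\tau)$ stay bounded, while $\xi'=O(|\xi|)$.
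Hence $\deg P\le2$ and $\deg Q\le3$, so the fibre at $\xi=\infty$ is additive.

The $j$-invariant of \eqref{weier} is $j(\tau)$, which is not constant.
So $S$ is a rational elliptic surface.
It has four multiplicative fibres, or two multiplicative fibres and one additive fibre.
In both cases $T$ has rank $12-4=8$.

It remains to list the fibres.
In case (a), let $m_{\max}$ be the largest entry of the signature.
Then $[\Omega:\Omega_0]=m_{\max}/2$, and a cusp $p$ lies under $m_{\max}/m_p$ branch points.
This gives rows 5, 6, 7, 9, 11 and 12.
In case (b), the two branch points lie over the two cusps with $m_p=2$, or both lie over the only such cusp.
The additive fibre has Euler number $10$, $9$, $8$ in rows 1, 2, 3, and $j$ is finite there.
So its type is $\mathrm{II}^*$, $\mathrm{III}^*$, $\mathrm{IV}^*$.
In rows 4, 8, 10 its Euler number is $7$, $10$, $8$, and $j$ has a pole.
So its type is $\I_1^*$, $\I_4^*$, $\I_2^*$.
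\qed

\medskip
The choices made in normalizing $u$ do not change the isomorphism class of $S$.
This proves Theorem~\ref{main} (1).

\subsection{The Mordell--Weil group}

\begin{thm}\label{MW}
The map $\chi\mapsto\chi\circ\phi$ is an isomorphism $\Hom(A,\Q/\Z)\simeq\MW(S)$.
Under the dual isomorphism $A\simeq T^*/\Lambda$, the element $g_p$ corresponds to $\pm\varpi+\Lambda$, where $\varpi$ is the weight in \eqref{local} for any fibre $\I_{k_p}$ over $p$.
\end{thm}

\pf
Rescaling \eqref{weier} by a square root of $\tau'\xi'$ identifies a smooth fibre $S_\xi$ with $\C/(\Z+\Z\tau)$, up to sign.
Since $\tau$ is defined up to $\Gamma$, we obtain a locally constant homomorphism $\phi:H_1(S_\xi,\Z)\to A$, defined up to sign.

The monodromy around a fibre $\I_{k_p}$ is $v\mapsto v\pm k_p(v\cdot\delta)\delta$, where the vanishing cycle $\delta$ satisfies $\phi(\delta)=g_p^{\pm1}$.
It fixes $\phi$, because $g_p^{k_p}=1$ by \eqref{k}.
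At most one singular fibre is additive, so these loops generate the fundamental group of the complement of the singular values.
Thus $\phi$ is monodromy invariant, and $\Hom(A,\Q/\Z)$ embeds in $\MW(S)$.

In each row of Table~\ref{tab} we have $\det T=|A|^2$.
Hence $|\MW(S)|=[\Lambda:T]=|A|$, and the embedding is onto.
The last assertion is \eqref{local}.
\qed

\subsection{The theta function}

Let $\lambda,\mu\in T^*$ represent $\phi(1)$ and $\phi(\tau)$, and put
\[
\Theta(\tau)=\sum_{v\in\lambda+\Lambda}e^{-2\pi i(v,\mu)}q^{(v,v)/2}.
\]

\begin{thm}\label{theta}
$\Theta$ is a non-zero constant multiple of $\eta^{12}F$.
\end{thm}

\pf
The lattice $\Lambda$ is even and unimodular of rank $8$.
Up to constant factors, $\tau\mapsto\tau+1$ replaces $(\lambda,\mu)$ by $(\lambda,\mu-\lambda)$.
By Poisson summation, $\tau\mapsto-1/\tau$ replaces it by $(-\mu,\lambda)$ and introduces a factor $\tau^4$.
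So $\Theta$ obeys the rule \eqref{mod} with weight $4$, and so does $\eta^{12}F$.
Both are forms for $\Gamma$ with multipliers.
At a cusp $p$, the expansion of $\eta^{12}F$ begins with $q^{r_p/2}$, and that of $\Theta$ is a sum over the coset of $\Lambda$ corresponding to $g_p$.

Let $r_p<1$ and $k=k_p$.
By Theorem~\ref{MW} the coset is $\pm\varpi+\Lambda$, where $(\varpi,\varpi)=r_p$.
Suppose that $\varpi+\beta$, with $\beta\in\Lambda$, has norm at most $r_p$.
Then $(\beta,\beta)<4$, so $\beta$ is zero or a root.
In the usual coordinates on $A_{k-1}$ we have $\varpi=\frac1k\sum_{i=2}^k(\varepsilon_1-\varepsilon_i)$.
A root $\beta\notin A_{k-1}$ therefore satisfies $|(\varpi,\beta)|<1$, and then $\varpi+\beta$ has norm greater than $r_p$.
So the shortest vectors of $\varpi+\Lambda$ are the $k$ shortest vectors of $\varpi+A_{k-1}$.
They differ by elements of $T$, so they occur in $\Theta$ with equal coefficients.
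Thus the expansion of $\Theta$ at $p$ begins exactly with $q^{r_p/2}$.
Such a cusp exists in every row, so $\Theta\ne0$.

Let $r_p=1$, which happens in rows 4, 8 and 10.
Then $g_p$ has order two, so a vector of norm less than one in its coset has the form $\beta/2$ for a root $\beta$.
Since $\beta/2\in T^*$, every root of $T$ is $\pm\beta$ or is orthogonal to $\beta$.
As $T$ has rank $8$, the root $\beta$ spans a component $A_1$ of $T$.
There is no such component in rows 4 and 8.
In row 10 the two components $A_1$ give the elements attached to the other two cusps, and these differ from $g_p$.
So $\Theta$ vanishes at $p$ at least as fast as $q^{1/2}$.

The two forms have the same total order of vanishing on $Y$.
In rows 4--12, $F$ has no zero in $\HH$, so their divisors agree.
In rows 1--3 their orders agree at all cusps.
The only other zero of $F$ is a simple zero at an elliptic point $p$, so the zeros of $\Theta$ in $\Gamma\backslash\HH$ have total order $1/\ell_p$.
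A zero at a non-elliptic point would contribute at least $1$.
In row 1, where $\ell_p=3$, a zero at the other elliptic point would contribute at least $\hf$.
So the divisors agree again.

The logarithmic derivative of $\Theta/(\eta^{12}F)$ is therefore a holomorphic differential on $Y\simeq\PP^1$, and hence zero.
\qed

\medskip
This completes the proof of Theorem~\ref{main}.

\section{Application to the moonshine VOA}

\subsection{The affine diagrams}

\noindent\textbf{Proof of Theorem~\ref{diagram}:}\quad
The quadruple $t=(s,s',s'g,sg)$ has product one, $t_2t_3=g$ and $A=\la g,ss'\ra$.
Since $\rho(g)<1$, Proposition~\ref{nonzero} gives $F\ne0$.
The cusp $p=i\infty$ has $n_p=k_p=N$, so $S$ has a fibre $\I_N$ over it.
In Table~\ref{tab}, the equality $n_p=k_p$ occurs only for $N\le6$.
For such $N$, the root sublattices $A_{N-1}$ of $E_8$ are conjugate under the Weyl group, and their orthogonal complement is the lattice $R$ in the statement.

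Write $T=A_{N-1}\oplus T'$, so that $T'$ is a root sublattice of full rank in $R$.
An element of $\Lambda$ pairs integrally with $\varpi$ if and only if it lies in $A_{N-1}\oplus R$.
Theorem~\ref{MW} therefore gives
\[
R/T'\simeq\Hom(A/\la g\ra,\Q/\Z).
\]
This group is cyclic, and its order $n$ is the order of $ss'$ modulo $\la g\ra$.
For $N=6$ we are in row 6, so $n=1$.

For $N\le5$ we use the argument of Borel and de Siebenthal.
Choose $v\in R\otimes\Q$ such that the character $e^{2\pi i(v,\cdot)}$ of $R$ has kernel $T'$.
After applying the affine Weyl group, we may assume that $v$ lies in the fundamental alcove.
The roots that pair integrally with $v$ are the roots of $T'$.
They have full rank, so $v$ is a vertex of the alcove.
Hence the diagram of $T'$ is the affine diagram of $R$ with the corresponding node deleted.
This vertex is zero or a fundamental weight divided by the label of the node, so the order $n$ of the character is that label.
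Finally, inspection of the five affine diagrams shows that two nodes with isomorphic complements are related by a symmetry.
\qed

\begin{rem}
Contract the zero section of $S$, and then successively $N-1$ components of the marked fibre.
The result is a weak del Pezzo surface of degree $N$, and $R$ is the orthogonal complement of its canonical class.
This attaches del Pezzo surfaces of degree $1$, $2$ and $3$ to the three groups below, a link of the kind sought in \cite{HM}.
\end{rem}

\subsection{The Monster, the Baby Monster and the Fischer group}

Let $V=V^\natural$, whose Miyamoto involutions are the 2A-involutions \cite{C} \cite{M1}.
The McKay--Thompson series give the following weights \cite{CN} \cite{B} \cite{DLM}:
\begin{equation}\label{weights}
\rho(nA)=1-\tfrac1n\quad(1\le n\le6),\qquad\rho(4B)=\tfrac78,\qquad\rho(2B)=1,\qquad\rho(3C)=\tfrac89.
\end{equation}
We also use the following facts from \cite{ATLAS} \cite{C} \cite{HLY}.
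\begin{itemize}
\item All nine classes in \eqref{mckay} occur as products of two 2A-involutions.
\item If $g\in2A$, then $C_\M(g)=2.\B$, and the $\{3,4\}$-transpositions of $\B$ lift to elements of $D_g$.
Their products fill the classes $1A,2B,2C,3A,4B$ of $\B$.
The class $2B$ lifts to involutions, and $2C$ lifts to elements of order four.
\item If $g\in3A$, then $N_\M(\la g\ra)=3.Fi_{24}$, and the 3-transpositions of $Fi_{24}$ lift to elements of $D_g$.
Their products fill the classes $1A,2A,3A$ of $Fi_{24}$.
\end{itemize}

\begin{thm}\label{monster}
For $g$ in the classes $1A$, $2A$ and $3A$ of $\M$, Theorem~\ref{diagram} gives McKay's correspondences for $E_8$, $E_7$ and $E_6$.
Explicitly, the class of $ss'$ in $\M$, $\B$ or $Fi_{24}$, the row of Table~\ref{tab} and the diagram $T'$ left after deleting the node are as follows.
\[
\begin{array}{c|ccccccccc}
\M&1A&2A&3A&4A&5A&6A&4B&2B&3C\\ \hline
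\text{row}&1&2&3&4&5&6&7&8&9\\
T'&E_8&A_1E_7&A_2E_6&A_3D_5&A_4^2&A_1A_2A_5&A_1A_7&D_8&A_8
\end{array}
\]
\[
\begin{array}{c|ccccc}
\B&1A&2B&3A&4B&2C\\ \hline
\text{row}&2&10&6&11&7\\
T'&E_7&A_1D_6&A_2A_5&A_1A_3^2&A_7
\end{array}
\qquad
\begin{array}{c|ccc}
Fi_{24}&1A&2A&3A\\ \hline
\text{row}&3&6&12\\
T'&E_6&A_1A_5&A_2^3
\end{array}
\]
In particular, every extremal rational elliptic surface with non-constant $j$-invariant is attached to four 2A-involutions of the Monster.
\end{thm}

\pf
For $g=1$ the group $A=\la ss'\ra$ is cyclic.
The row is determined by its order and by $\rho(ss')$, so \eqref{weights} gives the first table.

For $g\in2A$, the rows with a fibre $\I_2$ are 2, 10, 6, 11 and 7.
In them $A/\la g\ra$ has order $1$, $2$, $3$, $4$ and $2$.
Rows 10 and 7 are distinguished by $A\simeq\Z_2^2$ and $A\simeq\Z_4$, so they correspond to $2B$ and $2C$.

For $g\in3A$, the rows with a fibre $\I_3$ are 3, 6 and 12.
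In them $A/\la g\ra$ has order $1$, $2$ and $3$.

All twelve rows appear, and each of these surfaces is determined by its singular fibres \cite{MP}.
\qed

\begin{rem}
Apply Theorem~\ref{theta} to $(\tau_f,\tau_e,\tau_e,\tau_f)$.
Then $\lambda=0$, and the coefficient of $q$ in $\Theta$ is the sum of the values of a faithful character of $\Lambda/T$ on the $240$ roots.
In rows 1--9 these sums are
\[
240,\quad16,\quad-3,\quad-8,\quad-10,\quad-11,\quad-12,\quad-16,\quad-12.
\]
They agree with $2^{10}\la e,f\ra-16$ for the known inner products \cite{C} \cite{LYY}.
The value $-3$ belongs to the inner product $13/2^{10}$ of the algebra constructed in \cite{SY}.
Its surface has fibres $\I_1$, $\I_3$ and $\mathrm{IV}^*$.
\end{rem}

\end{document}
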